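\documentclass[10pt]{article}
\usepackage{amsfonts,a4wide,amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Jcal}{\mathcal{J}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\eps}{\varepsilon}

\title{An optimal lifting theorem for congruences\\ with modular forms, and the modular method}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose that an integral power series satisfying the Hecke relations is congruent modulo $m$ to a modular form of level $N$. We prove that its first $N^{1+\eps}$ coefficients are exactly those of a modular form of level $N$, as soon as $m$ is slightly larger than the Euclidean norm of its coefficients in about that range. This threshold is optimal up to a small power of $N$. We deduce that if the $\ell$-torsion of an elliptic curve over $\Q$ arises from a newform of squarefree level $N$ and $\ell\gg_\eps N^{3/2+\eps}$, then it arises from an elliptic curve of conductor dividing $N$. Kraus's bound for this step of the modular method is exponential in $N$.
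\end{abstract}

\section{Introduction}

The modular method attaches an elliptic curve $E$ to a solution of a Diophantine equation of prime exponent $\ell$, and shows that $E[\ell]$ arises from a newform $g$ whose level $N$ does not depend on the solution. If some coefficient $a_p(g)$ is irrational, then $\ell$ is bounded, because it divides the norm of $a_p(g)-a$ for a small integer $a$. This argument goes back to Mazur and Serre (\cite{Serre}, \S4.3). Kraus \cite{Kraus} made it uniform: $E[\ell]$ arises from an elliptic curve of conductor $N$ once
\begin{equation}\label{eqKraus}
\ell>\left(1+\sqrt{\mu/6}\right)^{2g^+(N)},
\end{equation}
where $\mu=[\SL_2(\Z):\Gamma_0(N)]$ and $g^+(N)$ is the number of newforms of weight $2$ and level $N$. Taking norms from a field whose degree may be of order $N$ makes this bound exponential, and the same loss appears in later work such as \cite{BS} and \cite{DP}.

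Our aim is to replace \eqref{eqKraus} by a small power of $N$. We first answer a more basic question: how large can $m$ be, if a series with small coefficients is modular modulo $m$ without agreeing with a modular form?

Throughout, $\chi$ is a real Dirichlet character modulo $N$ with $\chi(-1)=(-1)^k$, and $M_k(N,\chi)$ is the space of modular forms of weight $k$ and character $\chi$ on $\Gamma_0(N)$. We omit $\chi$ when it is trivial, and call a form \emph{integral} if its expansion lies in $\Z[[q]]$. A \emph{formal eigenform} of type $(k,N,\chi)$ is a series $F=\sum_{n\ge1}a_nq^n\in\Z[[q]]$ with $a_1=1$ and
\[
a_{pn}+\chi(p)p^{k-1}a_{n/p}=a_pa_n\qquad(n\ge1,\ p\nmid N\text{ prime}),
\]
where $a_{n/p}=0$ if $p\nmid n$. No modularity is assumed. We put $\|F\|_X=(\sum_{n<X}a_n^2)^{1/2}$.

\begin{thm}\label{thmmain}
Let $k\ge1$ and $0<\eps<1$, and let $N$ be large enough in terms of $k$ and $\eps$. Let $F$ be a formal eigenform of type $(k,N,\chi)$, and let $X\ge N^{1+\eps}$ and $m$ be integers with
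\begin{equation}\label{eqhyp}
m>X^{\eps}\,\|F\|_{2X}.
\end{equation}
Assume that $F\equiv g\pmod{(m,q^{2X})}$ for an integral form $g\in M_k(N,\chi)$. Then there is an integral form $\varphi\in M_k(N,\chi)$ such that
\[
\varphi=F+O(q^X)\qquad\text{and}\qquad\varphi\equiv g\pmod m.
\]
\end{thm}

\begin{rem}\hspace*{\fill}
\begin{itemize}
\item The theorem is optimal. For every $k\ge2$, it becomes false if $X^\eps$ is replaced by $X^{-k\eps}$ in \eqref{eqhyp} (Proposition \ref{propsharp}).
\item The proof multiplies the congruence by all forms of a large auxiliary weight. This gives a determinant which is divisible by a high power of $m$ and too small to be nonzero. The pattern is that of Laurent's interpolation determinants \cite{Laurent} and of Bost's algebraicity criteria \cite{Bost}.
\item The optimal threshold comes from Proposition \ref{propheight}: in large weight, the lattice of integral forms has very small covolume for its rank.
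\end{itemize}
\end{rem}

We say that $E[\ell]$ \emph{arises from} a newform $g$ if it becomes isomorphic, after extension of scalars, to the residual representation of $g$ at a prime $\lambda\mid\ell$. Let $N_0$ be the powerful part of $N$, so that $N_0=1$ for squarefree $N$.

\begin{thm}\label{thmell}
For every $\eps>0$ there is a constant $C(\eps)$ with the following property. Let $E/\Q$ be an elliptic curve and $\ell$ a prime such that $E[\ell]$ arises from a newform of weight $2$ on $\Gamma_0(N)$. Let $\Sigma$ be the set of bad primes of $E$ not dividing $N\ell$. Assume one of the following:

$(a)$ $\ell\ge C(\eps)\,N^{3/2+\eps}N_0^{7/4}$;

$(b)$ $\ell\ge C(\eps)\,N^{1+\eps}N_0^{5/4}$ and $|\Sigma|\le\log N$.

\noindent Then $E[\ell]\cong E'[\ell]$ for an elliptic curve $E'/\Q$ of conductor dividing $N$.
\end{thm}

\begin{cor}\label{corFermat}
For every $\eps>0$ there is a constant $C'(\eps)$ with the following property. Let $A,B,C$ be pairwise coprime odd integers and $R=\operatorname{rad}(ABC)$. Let $\ell\ge C'(\eps)R^{3/2+\eps}$ be a prime such that $ABC$ is free of $\ell$-th powers. If $Ax^\ell+By^\ell+Cz^\ell=0$ has a solution in nonzero integers, then there are coprime positive integers $a,b$ with $\operatorname{rad}(ab(a+b))=2R$.

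In particular, if $L$ is an odd prime which is neither a Fermat nor a Mersenne prime, then $x^\ell+y^\ell+L^rz^\ell=0$ has no solution in nonzero integers for $\ell\ge C'(\eps)L^{3/2+\eps}$ and $0<r<\ell$.
\end{cor}

The last equation is the one studied by Serre and Mazur, for which \eqref{eqKraus} is of size $\exp(O(L\log L))$. We do not claim that the exponent $3/2$ is optimal for elliptic curves. Theorem \ref{thmell} also does not assert that the given newform is itself rational. Its constant is ineffective only because of Siegel's theorem, applied to newforms with complex multiplication, and these do not occur in squarefree level.

Section 2 contains the height estimate and the analytic tools. Theorem \ref{thmmain} and its optimality are proved in Section 3, and the two applications in Section 4.

\section{Reminders on heights and Fourier coefficients}

\subsection{Sturm's bound and heights of subspaces}

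We have $N\le\mu\ll N\log\log3N$. The space $M_k(N,\chi)$ has an integral basis. If $f\in M_k(N,\chi)$ has coefficients in a number field and $v$ is a finite place, then $\sup_n|a_n(f)|_v$ is attained at some $n\le k\mu/12$. This is \emph{Sturm's bound} \cite{Sturm} (square $f$ to remove the character). Vanishing, integrality and congruences can therefore all be tested on these coefficients.

Let $K$ be a number field. We use the Euclidean norm at its infinite places and the maximum norm at its finite places. The height of a subspace $V\subset K^n$ with basis $x_1,\dots,x_r$ is
\[
H(V)=\prod_v\|x_1\wedge\dots\wedge x_r\|_v^{[K_v:\Q_v]/[K:\Q]}.
\]
It is invariant under extension of $K$. The following properties are standard \cite{Schmidt}.
\begin{itemize}
\item If $K=\Q$, then $H(V)$ is the covolume of $V\cap\Z^n$.
\item $H(V)=H(V^\perp)$, and $H(V)\le\prod_iH(Kx_i)$.
\item If an injective linear map $u:V\to K^{n'}$ has norm at most $1$ at the finite places and at most $\kappa$ at the infinite places, then $H(u(V))\le\kappa^rH(V)$.
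\end{itemize}

\subsection{The height of a space of modular forms}

\begin{prop}\label{propheight}
Let $N,w\ge3$, let $\chi$ be a real character modulo $N$ with $\chi(-1)=(-1)^w$, and let $U\ge w\mu$ be an integer. Let $V\subset\Q^U$ be the space of truncations modulo $q^U$ of the forms in $M_w(N,\chi)$ with rational coefficients. Then
\[
\log H(V)\le c\,\mu\log N+c_w\,\mu\log(2U/N),
\]
where $c$ is absolute and $c_w$ depends only on $w$.
\end{prop}

The dimension of $V$ is about $w\mu/12$, so what matters is that $c$ does not depend on $w$.

\begin{proof}
For $f\in M_w(N,\chi)$, the function $\tilde f(z)=f(z/N)$ is a form of character $\chi$ on $\Gamma=\Gamma^0(N)$. For each cusp $s$ of $\Gamma$, choose $\gamma_s\in\SL_2(\Z)$ sending $\infty$ to $s$, and let $h_s$ be its width. Then $h_s\le N=h_\infty$ and $\sum h_s=\mu$. Write
\[
\tilde f|\gamma_s=\sum_{\nu\ge0}a_s(\nu)q^\nu,
\]
where $\nu$ runs through a fixed coset of $h_s^{-1}\Z$. Put $a=\lfloor w/12\rfloor+1$ and $\Jcal f=(a_s(\nu))_{s,\,\nu\le a}$.

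Let $K=\Q(\zeta_N)$, and let $M$ be the $K$-span of the forms with rational coefficients. For $f\in M$, the $a_s(\nu)$ lie in $K$ and have bounded denominators. If $f$ has rational coefficients, the automorphism $\zeta_N\mapsto\zeta_N^t$ sends $\tilde f|\gamma$ to $\tilde f|\gamma'$, where $\gamma'$ is congruent modulo $N$ to the conjugate of $\gamma$ by $\operatorname{diag}(1,t)$ (see \cite{Shimura}, Chapter 6, or \cite{BN}). The conjugates of $\Jcal$ are thus maps of the same kind, for other choices of the $\gamma_s$.

We bound the height of $\Jcal M$, and then the norms of the map $u$ which sends $\Jcal f$ to the truncation of $f$.

\medskip
$\bullet$ \emph{The height of $\Jcal M$.} Put $w'=12a+2-w$, so that $3\le w'\le14$. For $h\in M_{w'}(\Gamma,\chi)$, the form $\tilde fh/\Delta^a$ has weight $2$, and the residue theorem gives
\begin{equation}\label{eqres}
\sum_sh_s\cdot\bigl(\text{constant term of }(\tilde fh/\Delta^a)|\gamma_s\bigr)=0.
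\end{equation}
This is a linear equation in $\Jcal f$. By Serre duality (\cite{Borcherds}, Theorem 3.1), these equations are the only obstructions to prescribing the principal parts and constant terms of a weakly holomorphic form of weight $2-w'$. They therefore define $\Jcal M$.

By a theorem of Khuri-Makdisi (\cite{KM}, Theorem 5.1), for $N\ge3$ every form of weight at least $2$ on $\Gamma(N)$ is a polynomial in the weight one Eisenstein series $E_\alpha$, $\alpha\in(\Z/N)^2$. We use this as in (\cite{Zywina}, \S7). The $E_\alpha$ are permuted by $\SL_2(\Z)$. With the usual normalisation, $2NE_\alpha\in\Z[\zeta_N][[q^{1/N}]]$, and all conjugates of its coefficient of $q^{n/N}$ are $O(N^2(n+1))$. The space $M_{w'}(\Gamma,\chi)$ is spanned by the forms
\[
h=(2N)^{w'}\sum_{\gamma\in\Gamma(N)\backslash\Gamma}\chi(\gamma)\,(E_{\alpha_1}\cdots E_{\alpha_{w'}})|\gamma .
\]
As $w'\le14$, the equation \eqref{eqres} for such an $h$ has coefficients in $\Z[\zeta_N]$ and height $\ll_wN^{c'}$, with $c'$ absolute. We need at most $\dim M_{w'}(\Gamma,\chi)\le3\mu$ equations, so
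\begin{equation}\label{eqHJ}
\log H(\Jcal M)\le3c'\mu\log N+O_w(\mu).
\end{equation}

$\bullet$ \emph{Finite places.} We adapt Sturm's argument. Scale $0\ne f\in M$ so that the largest $v$-adic absolute value of a coefficient of any $\tilde f|\gamma$, $\gamma\in\Gamma\backslash\SL_2(\Z)$, is $1$. Say that exactly $e\ge1$ of these series have nonzero reduction. The $e$-th elementary symmetric function of the $(\tilde f|\gamma)^2$ is a form of level one and weight $2we$. Its reduction is the product of the $e$ nonzero reductions, hence is nonzero. If $\|\Jcal f\|_v<1$, this reduction vanishes to order more than $2ea>2we/12$, contradicting Sturm's bound. So $\|\Jcal f\|_v=1$. Thus $u$ is well defined and has norm at most $1$ at $v$.

\medskip
$\bullet$ \emph{Infinite places.} Let $f\in M_w(N,\chi)$ be arbitrary. Implied constants depend only on $w$. Put
\[
\mathbf f=(\tilde f|\gamma)_{\gamma\in\Gamma\backslash\SL_2(\Z)},\qquad S(y)=\sup_x\|\mathbf f(x+iy)\|,\qquad b_j^2=\sum_sh_s\sum_{j\le\nu<j+1}|a_s(\nu)|^2 .
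\]
The coordinates of $\mathbf f$ are, up to sign, the $(\tilde f|\gamma_s)(z+n)$ with $0\le n<h_s$. For fixed $s$ and $j$, the vectors $(e^{2\pi in\nu})_{n}$ with $j\le\nu<j+1$ are orthogonal. Together with Parseval's identity, this gives
\begin{equation}\label{eqblocks}
b_je^{-2\pi(j+1)y}\le S(y)\le\sum_{i\ge0}b_ie^{-2\pi iy}.
\end{equation}
Let $\beta=\max_{j<a}b_j$, so that $\beta\le\sqrt N\,\|\Jcal f\|$.

The function $\|\mathbf f\|/|\Delta|^{w/12}$ is subharmonic and $\SL_2(\Z)$-invariant. On the standard fundamental domain truncated at height $Y\ge2$, its maximum is therefore attained at height $Y$. Every point of height $1/2$ is equivalent to a point of this truncated domain. Applying \eqref{eqblocks} at $y=Y$ and at $y=1/2$, we get
\[
S(1/2)\ll e^{2\pi Yw/12}S(Y)\ll e^{2\pi Yw/12}\beta+e^{-2\pi Y(a-w/12)}S(1/2).
\]
Since $a>w/12$, taking $Y$ large in terms of $w$ gives $S(1/2)\ll\beta$. By \eqref{eqblocks} again, $\|\mathbf f\|\ll\beta$ on the fundamental domain. The invariance of $y^{w/2}\|\mathbf f\|$ then gives $S(y)\ll\beta y^{-w}$ for $y\le1$, whence $b_j\ll\beta(j+1)^w$. Finally $h_\infty=N$, so
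\[
N\sum_{n<U}|a_n(f)|^2\le\sum_{j\le U/N}b_j^2\ll N\,\|\Jcal f\|^2(U/N)^{2w+1}.
\]
Hence $u$ has norm $\ll(U/N)^{w+1}$ at each infinite place. It is injective by Sturm's bound, and $\dim V\le w\mu$. The proposition now follows from \eqref{eqHJ}.
\end{proof}

\subsection{Rankin--Selberg estimates}

In this paragraph, newforms have weight $2$, trivial character and level dividing $N$. We write $\lambda_f(n)=a_n(f)/\sqrt n$, so that $|\lambda_f(n)|\le d(n)$. For the analytic continuation and convexity bounds of Rankin--Selberg $L$-functions, see (\cite{IK}, Chapter 5).

\begin{lem}\label{lemGram}
Let $\delta,\eta>0$ and let $N$ be large in terms of them. Let $\Fcal$ be a set of newforms, and assume $|\Fcal|^2N^{1+\delta}\le X\le N^3$. Then for all complex numbers $z_f$,
\[
\sum_{n<X,\ (n,N)=1}\Bigl|\sum_{f\in\Fcal}z_f\lambda_f(n)\Bigr|^2\ge N^{-\eta}X\sum_{f\in\Fcal}|z_f|^2 .
\]
\end{lem}

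\begin{proof}
The conductor of $f\times f'$ divides $N^2$ (compare Bushnell and Henniart's appendix to \cite{BTZ}). Indeed, the local exponent is at most $2$ when both forms have exponent at most $1$. A two-dimensional local representation with unramified determinant and exponent $e\ge2$ has the single Swan slope $e/2-1$. So the tensor product has exponent at most twice the larger of the two exponents.

The series $\sum_{(n,N)=1}\lambda_f(n)\lambda_{f'}(n)n^{-s}$ is $L(s,f\times f')/\zeta(2s)$ without its Euler factors at $N$. Fix a nonzero smooth function $0\le W\le1$ with compact support in $(0,1)$. Shifting the contour to just right of $\operatorname{Re}s=1/2$ and using convexity, we get
\[
\sum_{(n,N)=1}\lambda_f(n)\lambda_{f'}(n)W(n/X)=\mathbf 1_{f=f'}\,r_fX+O\bigl(N^{o(1)}(NX)^{1/2}\bigr).
\]
Here $r_f\ge N^{-o(1)}$, because $L(1,\Sym^2f)\ge N^{-o(1)}$ by \cite{HL}. Now expand the square with the weight $W(n/X)$. The error terms contribute at most $N^{o(1)}|\Fcal|(NX)^{1/2}\sum|z_f|^2\le N^{-\delta/2+o(1)}X\sum|z_f|^2$.
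\end{proof}

For forms without complex multiplication, the next argument is that of Duke and Kowalski \cite{DK}.

\begin{lem}\label{lemfew}
Let $\delta,\eta>0$. If the newforms in a set $\Fcal$ have the same coefficient at every prime $p\le N^\delta$ not dividing $N$, then $|\Fcal|\ll_{\delta,\eta}N^\eta N_0^{1/2}$.
\end{lem}

\begin{proof}
We first count all newforms with complex multiplication. They are nowhere Steinberg, so their levels divide $N_0$. Such a form comes from a Hecke character of conductor $\mathfrak m$ of a field of discriminant $-D$, with $D\operatorname{Nm}(\mathfrak m)\mid N_0$. Triviality of the nebentypus fixes the restriction of this character to the ideles of $\Q$, and forces $\mathfrak m=\overline{\mathfrak m}$. For given $D$, two such characters thus differ by a ring class character of conductor $c$ with $Dc^2\mid N_0$. The class number bound gives $\ll N_0^{1/2+\eta}$ forms in all.

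Assume now that no form in $\Fcal$ has complex multiplication. Each $\Sym^2f$ is then cuspidal on $\operatorname{GL}_3$ \cite{GJ}. Moreover $\Sym^2f\cong\Sym^2f'$ only if $f'$ is a twist of $f$ by a character of order at most $2$ (Ramakrishnan's appendix to \cite{DK}). This character is unramified outside $N$, so each $f$ has $N^{o(1)}$ twists in $\Fcal$.

Let $\sum^\flat$ denote a sum over squarefree integers prime to $N$. If $f'$ is not a twist of $f$ and $j\in\{1,2\}$, then $L(s,\Sym^jf\times\Sym^jf')$ is entire. Shifting to $\operatorname{Re}s=3/4$ gives
\[
\sum\nolimits^\flat\lambda_f(n^j)\lambda_{f'}(n^j)e^{-n/Y}\ll N^{c}Y^{3/4}
\]
with $c$ absolute. For twists we use the trivial bound $Y^{1+o(1)}$.

Since $\lambda_f(p)^2-\lambda_f(p^2)=1$, we can choose $j$ so that $|\lambda_f(p^j)|\ge1/2$ for at least half of the primes $p\nmid N$ in $(N^\delta/2,N^\delta]$. Fix an integer $r\ge8c/\delta$ and put $Y=N^{r\delta}$. If $n$ is a product of $r$ distinct such primes, $\lambda_f(n^j)$ does not depend on $f\in\Fcal$. Hence, for $N$ large,
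\[
\frac{|\Fcal|^2\,Y}{(\log N)^r}\ll\sum\nolimits^\flat\Bigl(\sum_{f\in\Fcal}\lambda_f(n^j)\Bigr)^2e^{-n/Y}\ll|\Fcal|\,Y^{1+o(1)}+|\Fcal|^2\,Y^{7/8}.
\]
This gives $|\Fcal|\le N^{o(1)}$.
\end{proof}

\section{Proof of the main theorem}

We will choose a multiple $w$ of $12$, and then $0<\delta\le\eps$, both in terms of $k$ and $\eps$ only. The level $N$ is large in terms of these choices. We first prove the conclusion of Theorem \ref{thmmain} under the assumptions
\begin{equation}\label{eqshort}
N^{1+\delta}\le X\le4N^{1+\delta},\qquad m>N^\eps\|F\|_{2X},
\end{equation}
and treat general $X$ at the end.

\medskip
$\bullet$ \emph{A meromorphic approximation to $F$.} Put $U=2X$ and identify $\Q[[q]]/(q^U)$ with $\Q^U$. Let $V$ and $V'$ be the images of the forms with rational coefficients in $M_w(N)$ and $M_{w+k}(N,\chi)$. Choose bases $A_1,\dots,A_r$ of $V\cap\Z^U$ and $B_1,\dots,B_{r'}$ of $V'\cap\Z^U$. By Riemann--Roch, $r\ge(w-1)\mu/12$. Consider
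\[
\Omega=FA_1\wedge\dots\wedge FA_r\wedge B_1\wedge\dots\wedge B_{r'}.
\]
As $gA_i\in V'$, replacing $F$ by $F-g$ does not change $\Omega$. So all coordinates of $\Omega$ are multiples of $m^r$.

The matrix of multiplication by $F$ on $\R^U$ has $U$ columns of norm at most $\|F\|_U$. The squares of its singular values thus have sum at most $U\|F\|_U^2$, and the product of any $r$ singular values is at most $(U\|F\|_U^2/r)^{r/2}$. If $\Omega\ne0$, it follows that
\[
m\le(U/r)^{1/2}\,\|F\|_U\,\bigl(H(V)H(V')\bigr)^{1/r}.
\]
By Proposition \ref{propheight} and \eqref{eqshort}, this implies
\[
\eps\log N<\log\frac m{\|F\|_U}\le\frac{24c}{w-1}\log N+O_{w,k}(1+\delta\log N).
\]
Choose $w$ with $24c/(w-1)\le\eps/2$, and then $\delta$ small enough. The inequality fails for large $N$, so $\Omega=0$.

There are therefore forms $A\in M_w(N)$ and $B\in M_{w+k}(N,\chi)$, with rational coefficients and $A\ne0$, such that $AF=B+O(q^{2X})$. The order of $A$ at $\infty$ is at most $w\mu/12\le X$. Hence the meromorphic form $\varphi=B/A$ satisfies $\varphi=F+O(q^X)$.

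\medskip
$\bullet$ \emph{The form $\varphi$ is an eigenform at small primes.} Let $\Pcal$ be the set of primes $p\le N^{\delta/3}$ not dividing $N$. For $p\in\Pcal$, put
\[
T_p\varphi(z)=\frac1p\sum_{b=0}^{p-1}\varphi\Bigl(\frac{z+b}p\Bigr)+\chi(p)p^{k-1}\varphi(pz).
\]
Since $F$ is a formal eigenform, $T_p\varphi-a_p\varphi$ vanishes at $\infty$ to order at least $X/p\ge N^{1+2\delta/3}$. Its product with $A(z)A(pz)\prod_bA((z+b)/p)$ lies in $M_{k+(p+2)w}(N,\chi)$. Sturm's bound for this space is $O(N^{\delta/3}\mu)$, so the product is zero. Thus
\begin{equation}\label{eqeigen}
T_p\varphi=a_p\varphi\qquad(p\in\Pcal).
\end{equation}

$\bullet$ \emph{There is no pole in the upper half-plane.} Otherwise, let $y_0$ be the largest imaginary part of a pole. Let $Z\subset\R/\Z$ be the set of $x$ such that $x+iy_0$ is a pole.

We first bound $|Z|$ from above. The poles are zeros of $A$, so they lie in at most $w\mu/4$ orbits of $\Gamma_0(N)$. Let $z$ be a pole of height $y_0$. Modulo $\Z$, the points of height $y_0$ in its orbit come from coprime pairs $(c,d)$ with $N\mid c$ and $|cz+d|=1$. Suppose two distinct such pairs were congruent modulo $2N$. Their midpoint $(c',d')$ would satisfy $N\mid c'$, $(d',N)=1$ and $|c'z+d'|<1$. Dividing it by $\gcd(c',d')$ would produce a pole higher than $y_0$. There are thus at most $4N^2$ pairs, and $|Z|\le w\mu N^2$.

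On the other hand, \eqref{eqeigen} evaluated at $pz$ reads
\[
\sum_{b=0}^{p-1}\varphi(z+b/p)=p\,a_p\varphi(pz)-\chi(p)p^k\varphi(p^2z),
\]
and the right-hand side has no pole of height $y_0$. So no coset of $G_p=p^{-1}\Z/\Z$ meets $Z$ in exactly one point. This forces $|Z|\ge2^{|\Pcal|}$, by induction on $|\Pcal|$. Indeed, two points of $Z$ in one coset of $G_p$ lie in different cosets of $\bigoplus_{p'\ne p}G_{p'}$, and the induction hypothesis applies to the intersection of $Z$ with each of these. As $|\Pcal|\ge N^{\delta/4}$, the two bounds are incompatible.

\medskip
$\bullet$ \emph{There is no pole at a cusp.} Otherwise, let $-\nu<0$ be the least order in $q$ of the $\varphi|\gamma$ for $\gamma\in\SL_2(\Z)$, attained at $\gamma_1$. Take $p\in\Pcal$, put $D=\operatorname{diag}(p,1)$, and choose $\gamma\in\SL_2(\Z)$ with $\gamma\equiv D^{-1}\gamma_1D\pmod N$. Then $\gamma_1D\gamma^{-1}\equiv D\pmod N$, so this matrix represents one of the $p+1$ cosets defining $T_p$. One term of $(T_p\varphi)|\gamma$ is therefore a nonzero multiple of $(\varphi|\gamma_1)(pz)$, of order $-p\nu$. The other terms are multiples of functions $(\varphi|\gamma')((z+b)/p)$, of order at least $-\nu/p$. So $(T_p\varphi)|\gamma$ has order $-p\nu<-\nu$, contradicting \eqref{eqeigen}.

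We have shown that $\varphi\in M_k(N,\chi)$. Its coefficients are rational, and the first $X$ of them are integers congruent to those of $g$. By Sturm's bound, $\varphi$ is integral and $\varphi\equiv g\pmod m$.

\medskip
$\bullet$ \emph{General $X$.} Put $L_j=2^jN$, and let $J\ge0$ be maximal with $L_J^{1+\delta}\le X$. Put $X_j=\lceil L_j^{1+\delta}\rceil$ for $j<J$, and $X_J=X$. By \eqref{eqhyp}, the assumptions \eqref{eqshort} hold at level $L_j$ with length $X_j$. We obtain forms $\varphi_j\in M_k(L_j,\chi)$ with $\varphi_j=F+O(q^{X_j})$. Now $X_j$ exceeds Sturm's bound at level $L_{j+1}$, so $\varphi_j=\varphi_{j+1}$. Hence $\varphi_J=\varphi_0$ has level $N$, which proves Theorem \ref{thmmain}. \qed

\begin{prop}\label{propsharp}
For $k\ge2$ and $0<\eps<1$, Theorem \ref{thmmain} is false if \eqref{eqhyp} is replaced by $m>X^{-k\eps}\|F\|_{2X}$.
\end{prop}

\begin{proof}
Let $N\equiv(-1)^k\pmod4$ be a large prime, $\chi$ the Legendre symbol and $X=\lceil N^{1+\eps}\rceil$. Consider the Eisenstein series $G=c_0+F\in M_k(N,\chi)$, where
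\[
c_0=\tfrac12L(1-k,\chi),\qquad F=\sum_{n\ge1}\sum_{d\mid n}\chi(d)d^{k-1}q^n.
\]
Write $|c_0|=m/e$ in lowest terms. By the functional equation, $m\gg_kN^{k-1/2}$. As $\|F\|_{2X}\ll_kX^{k-1/2}\log X$, we have $m>X^{-k\eps}\|F\|_{2X}$. If $ee'\equiv1\pmod m$, then $g=ee'G$ is integral and $g\equiv F\pmod m$.

If $\varphi$ existed, then $\Phi=G-\varphi$ would be $c_0+O(q^X)$. Sturm's bound at level $2N$ would give $\Phi(z)=\Phi(2z)$. So $\Phi$ would be a nonzero constant, which is impossible in weight $k$.
\end{proof}

\section{Applications to the modular method}

\begin{proof}[Proof of Theorem \ref{thmell}]
Let $g$ be the newform and $\lambda\mid\ell$ the prime given by the hypothesis. We may assume $\ell>163$, so that $E[\ell]$ is irreducible \cite{Mazur}, and absolutely irreducible because it is odd.

Let $p\nmid N\ell$. Then $E[\ell]$ is unramified at $p$, so $E$ has good or multiplicative reduction there. Put $a_p=a_p(E)$ if $p\notin\Sigma$, and $a_p=a_p(E)(p+1)=\pm(p+1)$ if $p\in\Sigma$. In both cases $a_p\equiv a_p(g)\pmod\lambda$. For bounded $N$, the norm argument recalled in the introduction concludes. So let $N$ be large, assume $\eps<1$, and put
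\[
\delta=\eps/4,\qquad X=\lceil N^{1+\delta}N_0\rceil,\qquad y=N^{\delta/2}N_0 .
\]
Put $Q=X$ in case $(a)$ and $Q=1$ in case $(b)$. The hypothesis on $\ell$ gives
\begin{equation}\label{eqell}
\ell\ge N^{2\delta}N_0^{1/4}Q^{1/2}X.
\end{equation}

$\bullet$ \emph{Lifting the congruence.} Set $a_\ell=0$, and $a_p=a_p(g)\in\{0,\pm1\}$ for $p\mid N$. Extend to all $n$ by the Hecke relations of weight $2$ and level $N$. This defines a formal eigenform $F$, with $a_n\equiv a_n(g)\pmod\lambda$ for all $n<2X$, since $2X<\ell$.

If $n_\Sigma$ is the $\Sigma$-part of $n$, then $|a_n|\le d(n)\sqrt{n\,n_\Sigma}$. We deduce that
\begin{equation}\label{eqmean}
\sum_{n<2X}a_n^2/n\le N^{o(1)}QX.
\end{equation}
This is clear in case $(a)$. In case $(b)$ we have $\sum_{n<2X}n_\Sigma\le2X\Psi$, where $\Psi$ counts the integers below $2X$ with all prime factors in $\Sigma$. For any $0<\eta<1$,
\[
\Psi\le(2X)^\eta\prod_{p\in\Sigma}(1-p^{-\eta})^{-1}\le(2X)^\eta\exp\bigl(O_\eta((\log N)^{1-\eta})\bigr),
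\]
so $\Psi\le N^{o(1)}$. By \eqref{eqell} and \eqref{eqmean}, we get $\ell>X^{\delta/3}\|F\|_{2X}$.

Write $g$ in a $\Z$-basis of the integral cusp forms, reduce its coordinates modulo $\lambda$, and apply an $\mathbb F_\ell$-linear projection from the residue field onto $\mathbb F_\ell$. Lifting the result gives an integral form congruent to $F$ modulo $(\ell,q^{2X})$. Theorem \ref{thmmain} now provides an integral $\varphi\in M_2(N)$ with $\varphi=F+O(q^X)$. By Sturm's bound, $\varphi\equiv g\pmod\lambda$, and $T_p\varphi=a_p\varphi$ for the primes $p\le y$ not dividing $N$.

For $t\in\Z[T_p:p\nmid N]$, put $\theta(t)=a_1(t\varphi)\in\Z$. Then $\theta(T_n)=a_n$ for $n<X$ prime to $N$. Since $g$ is an eigenform,
\begin{equation}\label{eqmult}
\theta(tt')\equiv\theta(t)\theta(t')\pmod\ell.
\end{equation}
Decomposing $\varphi$ into eigenforms gives $\theta=\sum_{f\in\Fcal}c_f\theta_f$, where the $\theta_f$ are distinct systems of eigenvalues, $c_f\ne0$ and $\sum c_f=1$. All of them satisfy $\theta_f(T_p)=a_p$ for $p\le y$, $p\nmid N$. We will show that $\Fcal$ consists of a single newform.

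\medskip
$\bullet$ \emph{The systems are cuspidal and few.} A cuspidal system has $|\theta_f(T_p)|\le2\sqrt p$. An Eisenstein system has $\theta_f(T_p)=\psi(p)+p\overline\psi(p)$ for a character $\psi$ modulo $N$, of absolute value at least $p-1$. Using one prime $p\nmid N$ in $[7,y]$, we see that the systems in $\Fcal$ are all cuspidal or all Eisenstein.

In the second case, $\theta(T_p)=p+1$ for $p\equiv1\pmod{N\ell}$. By Chebotarev's theorem, the absolute Galois group of $\Q(\zeta_{N\ell})$ then acts unipotently on $E[\ell]$, hence trivially by irreducibility. The image of Galois is thus abelian, contradicting absolute irreducibility.

So $\Fcal$ is a set of newforms of levels dividing $N$, and $\Sigma$ contains no prime $p\le y$. Lemma \ref{lemfew} gives $|\Fcal|\le N^{o(1)}N_0^{1/2}$, so Lemma \ref{lemGram} applies to $\Fcal$. With \eqref{eqmean}, it gives $\sum|c_f|^2\le N^{o(1)}Q$. Therefore
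\begin{equation}\label{eqcf}
\sum_{f\in\Fcal}|c_f|\le N^{o(1)}N_0^{1/4}Q^{1/2}.
\end{equation}
In case $(b)$, a prime $p\in\Sigma$ below $X$ would satisfy $p+1=|\theta(T_p)|\le N^{o(1)}N_0^{1/4}\sqrt p$, hence $p\le y$. So there is no such prime in that case. In both cases, $|a_n|\le N^{o(1)}(QX)^{1/2}$ for $n<X$.

\medskip
$\bullet$ \emph{Small operators act as scalars.} Let $t=T_p$ or $t=T_p-T_{p'}$, where $p,p'<X$ are primes not dividing $N$. We claim that
\begin{equation}\label{eqclaim}
|\theta(t)|\le N^\delta X^{1/2}\quad\Longrightarrow\quad\theta_f(t)=\theta(t)\ \text{ for all }f\in\Fcal.
\end{equation}
Let $n<X$ be prime to $N$. By \eqref{eqcf} and the bound on $a_n$,
\[
|\theta(tT_n)|\le N^{o(1)}N_0^{1/4}Q^{1/2}X,\qquad|\theta(t)\theta(T_n)|\le N^{\delta+o(1)}Q^{1/2}X.
\]
Both are less than $\ell/2$ by \eqref{eqell}, so \eqref{eqmult} gives $\theta(tT_n)=\theta(t)\theta(T_n)$. This says that $\sum_fc_f(\theta_f(t)-\theta(t))\lambda_f(n)=0$ for all such $n$. Lemma \ref{lemGram} proves the claim.

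\medskip
$\bullet$ \emph{There is only one system.} Suppose that $\Fcal$ contains two forms $f\ne f'$. By \eqref{eqclaim}, they have the same coefficient at every prime $p<X$ with $p\nmid N$ and $p\notin\Sigma$. For $n<X$ prime to $N$, we thus have $\lambda_f(n)=\lambda_{f'}(n)$ unless $n$ has a prime factor in $\Sigma$. Applying Lemma \ref{lemGram} to $\lambda_f-\lambda_{f'}$ yields
\[
\sum_{p\in\Sigma,\ p<X}\frac1p\ge N^{-o(1)}.
\]
So for some $P\in[y,X]$, the interval $[P,2P)$ contains at least $N^{-o(1)}P$ primes of $\Sigma$ which are below $X$ and have the same sign $a_p(E)$. Cut it into at most $2N^{-\delta/5}\sqrt P$ intervals of length at most $N^{\delta/5}\sqrt P$. One of them contains at least $N^{\delta/5-o(1)}\sqrt P$ of these primes. Two of those satisfy
\[
6\sqrt P<|p-p'|\le N^{\delta/5}\sqrt P.
\]
For $t=T_p-T_{p'}$ we have $|\theta(t)|=|p-p'|$, so \eqref{eqclaim} gives $|a_p(f)-a_{p'}(f)|>6\sqrt P$. But this difference is at most $4\sqrt{2P}$, a contradiction.

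Hence $\theta=\theta_f$ for one newform $f$. Its eigenvalues away from $N$ are integers, so it corresponds to an elliptic curve $E'$ of conductor dividing $N$. We have $a_p(E')\equiv a_p(g)\equiv a_p(E)$ for almost all $p$. As $E[\ell]$ is irreducible, $E[\ell]\cong E'[\ell]$.
\end{proof}

The deduction of the corollary follows Kraus \cite{Kraus}, with Theorem \ref{thmell} in place of \eqref{eqKraus}.

\begin{proof}[Proof of Corollary \ref{corFermat}]
We may assume $\gcd(x,y,z)=1$. As $ABC$ is free of $\ell$-th powers, the three terms are then pairwise coprime, and the even one is divisible by $2^\ell$. The associated Frey curve $E$ is semistable, has full rational $2$-torsion, and has minimal discriminant $2^{-8}(ABC)^2(xyz)^{2\ell}$. Since $\ell>R$, modularity and level lowering \cite{Wiles,Ribet} show that $E[\ell]$ arises from a newform of weight $2$ and level $2R$. Theorem \ref{thmell}$(a)$ provides a curve $E'$ with $E'[\ell]\cong E[\ell]$. Its conductor is exactly $2R$, because $E[\ell]$ is ramified at every prime dividing $2R$.

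Sturm's bound for $M_2(4R)$ is $O(R\log\log3R)$. Let $p\nmid2R$ be a prime up to this bound. For $C'(\eps)$ large, $\ell>(\sqrt p+1)^2$. So $E$ has good reduction at $p$, since otherwise $\ell$ would divide $p+1\pm a_p(E')$. It also follows that $a_p(E')=a_p(E)\equiv p+1\pmod4$.

Write $V_dh(z)=h(dz)$ and let $f$ be the newform of $E'$. Consider the two forms
\[
(1-a_2(E')V_2)f\qquad\text{and}\qquad\prod_{p\mid R}\bigl(1-p\,a_p(E')V_p\bigr)\sum_{n\text{ odd}}\sigma(n)q^n
\]
in $M_2(4R)$. Their Euler factors at $2$ are trivial. Their Euler factors at $p\mid R$ agree modulo $4$, because $a_p(E')(p+1)\equiv p+1\pmod4$. The forms therefore agree modulo $4$ up to Sturm's bound, hence everywhere. Thus $4\mid\#E'(\mathbb F_p)$ for all $p\nmid2R$.

By Katz's theorem \cite{Katz}, a curve isogenous to $E'$ has a group of rational points of order $4$. After a further $2$-isogeny if this group is cyclic, we get a curve with full rational $2$-torsion. Its $j$-invariant is $2^8(a^2+ab+b^2)^3/(ab(a+b))^2$ for some coprime positive integers $a,b$. This curve is semistable of conductor $2R$, so $\operatorname{rad}(ab(a+b))=2R$.

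When $R=L$ is prime, this means $L^u\pm1=2^v$ with $u,v\ge1$. That forces $L$ to be a Fermat or a Mersenne prime.
\end{proof}

\end{document}
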